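# The dimension of triangular solenoids without thinness or transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mohammadpour, Przytycki and Rams computed the Hausdorff dimension of a nonlinear, non-conformal triangular solenoid and of its stable slices, assuming thinness and transversality. We remove thinness in their $C^{1+\gamma}$ setting. We remove both hypotheses if the map is $C^\infty$, or if its weak stable component is affine on fibres. In each case every stable slice has dimension equal to the zero $s$ of the singular value pressure, and the attractor has dimension $1+s$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, let $D$ be the closed unit disc, and let $M=\mathbb T\times D$. A *triangular solenoid* is an injective $C^{1+\gamma}$ map $f:M\to M$, with $0<\gamma\le 1$, of the form
$$f(x,y,z)=(\eta(x),g(x,y),h(x,y,z)),\qquad \eta'>1,\quad 0<|\partial_zh|<|\partial_yg|<1 .$$
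Its attractor is $\Lambda=\bigcap_n f^n(M)$, with stable slices $\Lambda_x=\Lambda\cap(\{x\}\times D)$. With $P$ the topological pressure of $f|_\Lambda$, define $t_0$ and $s$ by
$$P(t_0\log|\partial_yg|)=0,\qquad P\big(\min(s,1)\log|\partial_yg|+\max(s-1,0)\log|\partial_zh|\big)=0 .$$
Thus $s=t_0$ whenever $t_0\le1$.

Over $[0,1]$ the unstable leaves are graphs $x\mapsto(y_\omega(x),z_\omega(x))$, indexed by backward itineraries $\omega$. The solenoid is *transversal* if
$$\omega\ne\omega',\ \ y_\omega(x)=y_{\omega'}(x)\quad\Longrightarrow\quad y'_\omega(x)\ne y'_{\omega'}(x).$$
It is *thin* if $\log|\eta'\,\partial_yg|$ has negative mean for the equilibrium state of $t_0\log|\partial_yg|$. By Ruelle's inequality, thinness forces $t_0<1$.

### Previous results

The best known result for nonlinear maps is Theorem A of Mohammadpour, Przytycki and Rams [MPR]: *if $f$ is thin and transversal, then $\dim_H\Lambda_x=t_0$ for every $x$, and $\dim_H\Lambda=1+t_0$.*

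It builds on work of Bothe [Bo], Simon [Si], and Hasselblatt and Schmeling [HS]. For thin linear solenoids, [HS] allows tangencies of finite order, and so covers real analytic data. Extending the nonlinear theory to real analytic, non-transversal solenoids is posed as a challenge in [MPR].

The other closely related results are the following.

- Rams [Ra] treated a class of thick linear solenoids. Bortolotti and da Silva [BS] treated strongly contracting transversal solenoids in higher dimensions.
- Ren [Re] proved that the attractor of the planar map $(dx,\lambda y+u(x))$, with $u$ real analytic, is either a graph or has the expected dimension.
- Galli, Passaglia and Ulliana [GPU] obtained the expected dimension for $(dx,Ay+\phi(x))$, where $A$ is a constant matrix, for almost every sufficiently smooth $\phi$.
- Leclerc and Ren [LR] proved polynomial Fourier decay for nonlinear real analytic planar skew products without transversality. This does not determine the dimension.
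- Li, Pan, Tong and Xu [LPTX] proved the pressure formula for a different class of systems: surface repellers and planar iterated function systems whose strong direction depends on the itinerary.

### New results

Consider three alternative hypotheses.

- **(a)** $\eta$ and $g$ are $C^\infty$.
- **(b)** $g(x,y)=\lambda(x)y+u(x)$.
- **(c)** Transversality holds.

**Theorem A.** *Let $f$ be a triangular solenoid satisfying at least one of (a), (b), (c). Then*
$$\dim_H\Lambda_x=\dim_B\Lambda_x=s\ \text{ for every }x\in\mathbb T,\qquad \dim_H\Lambda=\dim_B\Lambda=1+s .$$

Case (c) is the theorem of [MPR] with thinness removed, including the range $s\ge1$. Case (a) covers every smooth triangular solenoid, so it answers the challenge in [MPR] without even needing analyticity. Case (b) covers the linear class of [HS] with no condition on tangencies or on $d\lambda$. For all these maps the theorem confirms the conjecture of [HS] that the dimension is the sum of the stable and unstable dimensions.

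Most of the work concerns the planar factor, which need not be injective. Here $t_0$ is defined by the pressure of $T$.

**Theorem B.** *Let $I$ be a compact interval. Let $T(x,y)=(\eta(x),g(x,y))$ be a $C^{1+\gamma}$ self-map of $\mathbb T\times I$ with $\eta'>1$ and $0<|\partial_yg|<1$, satisfying (a), (b) or (c). Then either $\hat\Lambda=\bigcap_nT^n(\mathbb T\times I)$ is the graph of a function, or*
$$\dim_H\hat\Lambda_x=\dim_B\hat\Lambda_x=\min(1,t_0)\ \text{ for every }x,\qquad \dim_H\hat\Lambda=\dim_B\hat\Lambda=1+\min(1,t_0).$$

This extends Ren's dichotomy for the attractor to nonlinear maps and to non-analytic maps, and it holds on every fibre. Exact overlaps are allowed. For example, take $(dx,\lambda y+u(x))$ with $d\ge 3$ and a smooth $u\not\equiv0$ supported in $(0,1/d)$. Uncountably many of the leaves $y_\omega$ vanish identically, yet the dimension does not drop.

### Method

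The main new step is Proposition 3, an exponential separation estimate that needs no transversality. Distinct cylinders of generation $n$ over $x$ are copies of the slices over distinct $n$-th preimages of $x$, and these preimages are automatically exponentially separated. If two such copies nearly coincided, the slope $y'_\omega$ would be a Lipschitz function of the position $y_\omega$. Leaves could then never cross, which is topologically impossible.

The passage from separation to dimension uses Hochman's inverse theorem [Ho]. It follows the linearization strategy of [BHR, RS] and the multiscale entropy method of [HoS]. The moment estimate in Section 4 adapts an argument of [PS]. Discarding polynomial parts, as in Lemma 4, is in the spirit of [TZ].

## 2. Leaves and crossings

Sections 2–4 concern $T$, with $I=[0,1]$ after an affine change of coordinate. In case (a) we take $\gamma=1$. Logarithms are to base 2. Unless indicated, constants do not depend on words, points or scales.

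Let $d\ge2$ be the degree of $\eta$. After a rotation, $\eta$ lifts to a diffeomorphism of $\mathbb R$ with $\eta(0)=0$ and $\eta(x+1)=\eta(x)+d$. Put $\mathcal A=\{0,\dots,d-1\}$ and $\Sigma=\mathcal A^{\mathbb N}$. For $w\in\mathcal A^n$ and $x\in[0,1]$ define
$$\tau_wx=\eta^{-n}(x+w_1+dw_2+\dots+d^{n-1}w_n),\qquad T^n(\tau_wx,y)=(x,g_w(x,y)).$$
The intervals $\tau_w[0,1]$ with $|w|=n$ tile $[0,1]$. We have $\tau_{wv}=\tau_v\circ\tau_w$ and $g_{wv}(x,y)=g_w(x,g_v(\tau_wx,y))$.

Write $\omega|n$ for the prefix of length $n$. The leaves are $y_\omega(x)=\lim_ng_{\omega|n}(x,0)$. They satisfy
$$\hat\Lambda_x=\{y_\omega(x):\omega\in\Sigma\},\qquad y_{w\omega}(x)=g_w(x,y_\omega(\tau_wx)).\tag{1}$$
Moreover $y_\omega(1)=y_{S\omega}(0)$, where $S$ is addition of 1 with carry. The map $S$ is a minimal homeomorphism of $\Sigma$.

Set
$$\lambda_w=\sup|\partial_yg_w|,\qquad\theta=\sup|\partial_yg|,\qquad\sigma=\sup\frac1{\eta'},\qquad\Theta=\frac{\sup\eta'}{\inf|\partial_yg|}.$$
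Each of $\tau_w'$, $|\partial_yg_w|$ and their product is at least $\Theta^{-|w|}$. Passing to an iterate changes neither the leaves, nor (a)–(c), nor $t_0$ and $s$. So we assume $\theta\le1/2$.

We use three standard estimates.

**(D1)** The functions $g_w(\cdot,y)$ and $y_\omega$ are uniformly bounded in $C^{1+\gamma}$. Hence $\omega\mapsto y_\omega$ is continuous into $C^1$.

**(D2)** The functions $\log|\partial_yg_w|$ are $\gamma$-Hölder with a uniform constant. Hence $|\partial_yg_w|\asymp\lambda_w$ and $\lambda_{wv}\asymp\lambda_w\lambda_v$.

**(D3)** In cases (a) and (b), $|\partial_y^lg_w|\le C_l\lambda_w$ for every $l\ge1$.

For (D1), prefixing a letter $i$ replaces the derivative $y'$ of a graph by $\tau_i'\cdot(\partial_xg+\partial_yg\,y')\circ\tau_i$. Up to a bounded additive term, this contracts the supremum of $y'$, and then its Hölder seminorm, by the factor $\theta$.

For (D2), $\log|\partial_yg_w|$ is a sum of $n=|w|$ values of $\log|\partial_yg|$. When $(x,y)$ changes to $(x',y')$, the $i$-th argument moves by at most $C\sigma^i|x-x'|+\theta^{n-i}|y-y'|$. Differentiating the same sum in $y$ gives (D3) by induction on $l$.

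The next lemma is a version of the topological fact, also used in [MPR], that projected leaves must meet.

**Lemma 1.** *Let $\psi_\omega(x)$ be real and continuous on $\Sigma\times[0,1]$, with $\psi_\omega(1)=\psi_{S\omega}(0)$. If any two of the functions $\psi_\omega$ are equal or have disjoint graphs, then they are all equal.*

*Proof.* Let $\Omega$ be the nonempty closed set of $\omega$ maximizing $\psi_\omega(0)$. The order of the graphs does not depend on $x$. So each $\omega\in\Omega$ also maximizes $\psi_\omega(1)=\psi_{S\omega}(0)$. Hence $S\Omega\subset\Omega$, and $\Omega=\Sigma$ by minimality. All the graphs therefore meet over $0$, so they coincide. ∎

From now until the end of Section 4, assume that $\hat\Lambda$ is not a graph. Equivalently, the $y_\omega$ are not all equal.

**Lemma 2.**

1. *For every $K$ there are $x,\omega,\omega'$ with $|y'_\omega(x)-y'_{\omega'}(x)|>K|y_\omega(x)-y_{\omega'}(x)|$.*
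2. *For every $r$ there is $\delta_r>0$ such that every $\hat\Lambda_x$ contains $r$ points at mutual distances greater than $\delta_r$.*

*Proof.* If part 1 failed, Gronwall's inequality would show that leaves which meet are equal. This contradicts Lemma 1.

For part 2, the set $\{x\in\mathbb T:\#\hat\Lambda_x\ge k\}$ is open by (1). It is forward invariant under $\eta$ because each $g(x,\cdot)$ is injective. So it is empty or all of $\mathbb T$, and $\#\hat\Lambda_x\in\mathbb N\cup\{\infty\}$ is constant.

If this constant were finite, $g(x,\cdot)$ would map $\hat\Lambda_x$ onto $\hat\Lambda_{\eta(x)}$. Then $\sup_x\operatorname{diam}\hat\Lambda_x\le\theta\sup_x\operatorname{diam}\hat\Lambda_x$, and $\hat\Lambda$ would be a graph. So every slice is infinite. Compactness of $[0,1]$ gives a uniform $\delta_r$. ∎

## 3. Exponential separation

Fix a probability vector $p=(p_i)_{i\in\mathcal A}$ with positive entries, and let $\mu=p^{\mathbb N}$. Let $m$ be the law of $\lim_n\tau_{i_1}\circ\dots\circ\tau_{i_n}(0)$, where the letters are independent with law $p$. Then $m=\sum_ip_i(\tau_i)_*m$.

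An interval of length less than $\Theta^{-n}$ meets at most two of the intervals $\tau_w[0,1]$ with $|w|=n$, so it has $m$-measure at most $2(\max p_i)^n$. Thus there is $c>0$ such that
$$m(J)\le C|J|^c\quad\text{for every interval }J.\tag{2}$$

**Proposition 3.** *Under (a), (b) or (c), there is an integer $B$ such that for all large $n$ and all distinct $w,w'\in\mathcal A^n$,*
$$(m\times\mu)\{(x,\omega):|y_{w\omega}(x)-y_{w'\omega}(x)|\le2^{-Bn}\}\le d^{-3n}.$$

### Case (c)

Let $a,b\in\Sigma$ have different first letters, and put $\Delta=y_a-y_b$. By compactness, $|\Delta|+|\Delta'|$ has a positive lower bound independent of $a$ and $b$. By (D1), the functions $\Delta'$ are equicontinuous. So for small $\varepsilon$, the set $\{|\Delta|\le\varepsilon\}$ is covered by $C$ intervals of length $C\varepsilon$.

Fix $\omega$ and write $w\omega=ua$, $w'\omega=ub$, where $|u|<n$ and $a_1\ne b_1$. By (1),
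$$|y_{w\omega}(x)-y_{w'\omega}(x)|\ge\Theta^{-n}|\Delta(\tau_ux)| .$$
The exceptional values of $x$ therefore lie in $C$ intervals of length $C\Theta^{2n}2^{-Bn}$. Apply (2) with $B$ large, and integrate over $\omega$. ∎

### Cases (a) and (b)

Here we prove the estimate for every fixed $x$.

For a function $E$ on $I$, define
$$\mathcal L_{x,v}E(y)=\frac{E(g_v(x,y))-\partial_xg_v(x,y)}{\tau_v'(x)\,\partial_yg_v(x,y)} .$$
This is the pullback of $E$ viewed as a field of slopes. Differentiating (1) gives, with $\xi=\tau_vx$,
$$y'_{v\omega}(x)-E(y_{v\omega}(x))=\tau_v'(x)\,\partial_yg_v(x,y_\omega(\xi))\,\big[y'_\omega(\xi)-\mathcal L_{x,v}E(y_\omega(\xi))\big].\tag{3}$$

In case (a), fix an integer $r\ge2$ with $\theta^{r-1}\le\Theta^{-5}$, and call $E$ *$k$-admissible* if $\|E\|_{C^r}\le\Theta^{4k}$. In case (b), put $r=2$, and call $E$ *$k$-admissible* if it is affine. Let $M_0=1+\sup_{\omega,x}|y'_\omega(x)|$.

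**Lemma 4.** *There is a constant $K$ with the following property. Let $E$ be $|v|$-admissible and let $Q=\mathcal L_{x,v}E$. If $|Q|\le M_0$ at $r$ points of $I$ with mutual distances at least $\delta_r$, then $Q$ is $K$-Lipschitz.*

*Proof.* In case (b), $Q$ is affine and the claim is immediate.

In case (a), let $k=|v|$. For $1\le i\le k$ put
$$G_i=g_{v|i}(x,\cdot),\qquad \ell_i=\lambda_{v|i},\qquad b_i=\frac{\partial_xg}{\partial_yg}(\tau_{v|i}x,\cdot),\qquad V_i=(G_i'b_i)\circ G_i^{-1}.$$
Also put $G_0=\mathrm{id}$ and $\ell_0=1$. The function $V_i$ is defined on $G_i(I)\supset G_k(I)$. Since $G_k=g(\tau_{v|1}x,\cdot)\circ\dots\circ g(\tau_{v|k}x,\cdot)$, the chain rule gives
$$\partial_xg_v(x,y)=\sum_{i=1}^k\tau'_{v|i}(x)\,V_i(G_k(y)).$$
By (D2) and (D3), the derivatives of $G_i/\ell_i$ of orders $1,\dots,r+1$ are uniformly bounded, and the first is bounded away from zero. Hence $|V_i^{(r)}|\le C\ell_i^{1-r}$.

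Let $\Psi=G_k/\ell_k$. Then $Q=(R\circ\Psi)/\Psi'$, where
$$R(Y)=\frac1{\tau_v'(x)\ell_k}\Big(E(\ell_kY)-\sum_{i=1}^k\tau'_{v|i}(x)V_i(\ell_kY)\Big),\qquad Y\in\Psi(I).$$
We have $\tau'_{v|i}/\tau'_v\le\Theta^{k-i}$ and $\ell_k/\ell_i\le\theta^{k-i}$. By the choice of $r$,
$$|R^{(r)}|\le(\Theta\theta^{r-1})^k\|E\|_{C^r}+C\sum_{i=1}^k(\Theta\theta^{r-1})^{k-i}\le C .$$
The interval $\Psi(I)$ has length at most 1, and by hypothesis $R$ is uniformly bounded at $r$ uniformly separated points of it. Lagrange interpolation and Rolle's theorem give $\|R\|_{C^1}\le C$. Therefore $|Q'|\le K$ for a uniform $K$. ∎

Next we show that every cylinder contains a subcylinder of bounded relative depth on which a given admissible function fails to predict the slope.

**Lemma 5.** *There are $L\in\mathbb N$ and $c_1>0$ such that for every $x$, every word $v$ and every $|v|$-admissible $E$, some $u\in\mathcal A^L$ satisfies*
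$$|y'_{vu\omega}(x)-E(y_{vu\omega}(x))|\ge c_1\Theta^{-|v|}\qquad\text{for all }\omega\in\Sigma .$$

*Proof.* Take $K$ from Lemma 4. Part 1 of Lemma 2 gives a point $\xi_*$ and sequences $\omega^{r+1},\omega^{r+2}$ for this $K$. Part 2 gives $\omega^1,\dots,\omega^r$ whose leaves are more than $\delta_r$ apart at $\xi_*$.

By (D1) there are $l\in\mathbb N$, $c\in(0,1)$ and $u_0\in\mathcal A^l$, with $\xi_*\in\tau_{u_0}[0,1]$, such that the following holds. Whenever $\xi\in\tau_{u_0}[0,1]$ and $a^i|l=\omega^i|l$ for all $i$, the points $y_{a^1}(\xi),\dots,y_{a^r}(\xi)$ are $\delta_r$-separated, and
$$|y'_{a^{r+1}}(\xi)-y'_{a^{r+2}}(\xi)|>K|y_{a^{r+1}}(\xi)-y_{a^{r+2}}(\xi)|+2c.\tag{4}$$

Given $x,v,E$, put $\xi=\tau_{vu_0}x\in\tau_{u_0}[0,1]$ and $Q=\mathcal L_{x,vu_0}E$. Note that $E$ is also $|vu_0|$-admissible. Suppose that each of the $r+2$ cylinders $[\omega^i|l]$ contains a sequence $a^i$ with
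$$|y'_{a^i}(\xi)-Q(y_{a^i}(\xi))|<c .$$
The first $r$ of these inequalities and Lemma 4 show that $Q$ is $K$-Lipschitz. The last two then contradict (4).

So for some $i$, we have $|y'_a(\xi)-Q(y_a(\xi))|\ge c$ for all $a\in[\omega^i|l]$. Take $u=u_0(\omega^i|l)$, $L=2l$ and $c_1=c\Theta^{-l}$, and apply (3) to the word $vu_0$. ∎

**Lemma 6.** *Let $n$ be large, let $w,w'\in\mathcal A^n$ be distinct, and let $x\in[0,1]$. For every word $v$ of length $N\ge n$ there is $u\in\mathcal A^L$ with*
$$|y_{wvu\omega}(x)-y_{w'vu\omega}(x)|\ge\Theta^{-5N}\qquad\text{for all }\omega\in\Sigma .$$

*Proof.* We first choose where to split $v$. For $0\le j\le N$ let $\Delta_j=|\tau_{w(v|j)}x-\tau_{w'(v|j)}x|$. Then
$$\Theta^{-n-j}\le\Delta_j\le\sigma^j,\qquad \Delta_{j+1}\ge\Delta_j/\Theta .$$

In case (b), take $j=N$ and $k=0$.

In case (a), let $j$ be the first index with $\Delta_j\le\Theta^{-2(N-j)}$, and put $k=N-j$. This index exists because $\Delta_N\le1$. It is positive because $\Delta_0\ge\Theta^{-N}$. By minimality,
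$$\Theta^{-2k-3}\le\Delta_j\le\Theta^{-2k}.\tag{5}$$
Since $\Delta_j\le\sigma^{N-k}$, it follows that $k\to\infty$ uniformly as $N\to\infty$.

In both cases, therefore,
$$\Delta_j^\gamma\,\Theta^k\to0\quad\text{uniformly as }N\to\infty.\tag{6}$$

Write $v=v'v''$ with $|v'|=j$ and $|v''|=k$. By symmetry we may assume $\ell:=\lambda_{w'v'}\ge\lambda_{wv'}$. Put
$$G=g_{wv'}(x,\cdot),\qquad\tilde G=g_{w'v'}(x,\cdot),\qquad\xi=\tau_{wv'}x,\qquad\xi+t=\tau_{w'v'}x ,$$
so that $|t|=\Delta_j$. We must bound from below
$$F(a):=y_{w'v'a}(x)-y_{wv'a}(x)=\tilde G(y_a(\xi+t))-G(y_a(\xi))$$
for $a=v''u\omega$.

If $|G(0)-\tilde G(0)|\ge3\ell$, then $|F|\ge\ell\ge\Theta^{-2N}$ everywhere, and any $u$ will do.

Otherwise put
$$E=\frac{G-\tilde G}{t\,\tilde G'} .$$
In case (b) this function is affine. In case (a), (D2), (D3) and (5) give $\|E\|_{C^r}\le C/|t|\le\Theta^{4k}$ for large $N$. So $E$ is $k$-admissible in both cases.

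By Taylor's formula and (D1)–(D3),
$$F(a)=t\,\tilde G'(y_a(\xi))\,\big[y_a'(\xi)-E(y_a(\xi))+O(|t|^\gamma)\big].$$
Choose $u$ by applying Lemma 5 to $\xi$, $v''$ and $E$. By (6), for large $N$ and $a=v''u\omega$, the bracket has modulus at least $c_1\Theta^{-k}/2$. Thus
$$|F(a)|\ge\tfrac12c_1\Theta^{-2(n+j)-k}\ge\tfrac12c_1\Theta^{-4N}\ge\Theta^{-5N}.\qquad∎$$

*Proof of Proposition 3 in cases (a) and (b).* Apply Lemma 6 to all words of lengths $n,n+L,\dots,n+(i-1)L$ in turn. At each step it discards at least the proportion $(\min p)^L$ of every remaining cylinder. Therefore
$$\mu\{\omega:|y_{w\omega}(x)-y_{w'\omega}(x)|<\Theta^{-5(n+iL)}\}\le\big(1-(\min p)^L\big)^i .$$
Take $i$ to be a sufficiently large fixed multiple of $n$, and then take $B$ large. ∎

## 4. Entropy

For a compactly supported probability measure on $\mathbb R$, or a random variable with that law, let $H_j$ be the Shannon entropy with respect to the dyadic intervals of length $2^{-j}$. Put $H_{j,k}=H_{j+k}-H_j$. We use the following standard facts; see [Ho].

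- We have $0\le H_{j,k}\le k$, and both $H_j$ and $H_{j,k}$ are concave in the measure.
- $H_j$ changes by $O(1)$ under a uniformly bi-Lipschitz map, in particular a translation. It also changes by $O(1)$ under a pointwise perturbation of size $O(2^{-j})$.
- By telescoping,
$$\frac1k\sum_{j=n}^{N-1}H_{j,k}=H_N-H_n+O(k).\tag{7}$$

The first two facts give $H_{j,k}(\zeta*\vartheta)\ge H_{j,k}(\zeta)-O(1)$.

The next statement is [Ho, Theorem 2.7], after averaging over the components at each scale.

**Inverse theorem (Hochman).** *For every $\varepsilon>0$ and $l\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $k$. Let $\zeta,\vartheta$ be probability measures on $[0,1]$ with $H_k(\zeta*\vartheta)<H_k(\zeta)+\delta k$. Then at least $(1-\varepsilon)k$ indices $i\in\{1,\dots,k\}$ satisfy $H_{i,l}(\zeta)\ge(1-\varepsilon)l$ or $H_{i,l}(\vartheta)\le\varepsilon l$.*

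Let $\hat\mu_x$ be the law of $y_\omega(x)$ under $\mu$. Let $w_j(\omega)$ be the shortest prefix $w$ of $\omega$ with $\lambda_w\le2^{-j}$. We say that such a word has *level $j$*. It satisfies $\lambda_w\asymp2^{-j}$.

For $w$ of level $j$, call the law $\hat\mu_{x,w}$ of $y_{w\omega}(x)$ a *piece of level $j$*. It is supported in an interval of length $2^{-j}$. For each $j'\ge j$ it is a convex combination of pieces of level $j'$. By (1) and (D2),
$$H_{j,k}(\hat\mu_{x,w})=H_k(\hat\mu_{\tau_wx})+O(1).\tag{8}$$

**Lemma 7.** *Let $\alpha_k=\inf_xH_k(\hat\mu_x)$. Then $\alpha=\lim_k\alpha_k/k$ exists, and $\int H_k(\hat\mu_x)\,dm(x)=\alpha k+o(k)$.*

*Proof.* Put $\alpha=\liminf\alpha_k/k$ and $e_k(x)=H_k(\hat\mu_x)-\alpha_k\ge0$. Concavity and (8) give
$$H_{j,k}(\hat\mu_x)\ge\alpha_k+\int e_k(\tau_{w_j(\omega)}x)\,d\mu(\omega)-O(1).$$
Let $c=1/\log\Theta$. Since $\theta\le1/2$, every prefix $\omega|i$ with $i<cN$ equals $w_j(\omega)$ for some $j<N$. Summing over $j<N$ and using (7), we get
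$$kH_N(\hat\mu_x)+O(k^2)\ge N(\alpha_k-O(1))+\sum_{i<cN}\int e_k(\tau_{\omega|i}x)\,d\mu(\omega).$$

Let $x'$ have law $m$ and be independent of $\omega$. Then $\tau_{\omega|i}x'$ has law $m$ and lies within $\sigma^i$ of $\tau_{\omega|i}x$. The leaves are uniformly Lipschitz, so once $\sigma^i\le2^{-k}$, the $i$-th integral equals $\int e_k\,dm+O(1)$.

Take the infimum over $x$, divide by $N$, and let $N\to\infty$. This gives
$$k\alpha\ge\alpha_k+c\int e_k\,dm-O(1),$$
and both assertions follow. ∎

**Lemma 8.** *Suppose $\alpha<1$, and let $0<\beta<1$. There is $\rho\in(0,1)$ such that for every piece $\zeta$ of level $j$ and every compactly supported probability measure $\vartheta$,*
$$H_{j,k}(\zeta*\vartheta)\ge\alpha k+\rho\big(H_{j,k}(\vartheta)-\beta k\big)-o(k).$$
*The error is uniform in $j$, $\zeta$ and $\vartheta$.*

*Proof.* The quantity $H_{j,k}(\vartheta)$ is the average of $H_{j,k}$ over the conditional measures of $\vartheta$ on dyadic intervals of length $2^{-j}$. By concavity we may assume that $\vartheta$ is supported in one such interval.

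Translate $\zeta$ and $\vartheta$ and dilate them by $2^j$, obtaining measures $\zeta',\vartheta'$ on $[0,1]$. By (8) and concavity,
$$H_{i,l}(\zeta')\ge\alpha_l-O(1)\qquad\text{for all }i\ge0,\ l\ge1 .$$
In particular $H_k(\zeta'*\vartheta')\ge H_k(\zeta')-O(1)\ge\alpha k-o(k)$. This proves the lemma when $H_k(\vartheta')<\beta k$. It remains to show that, for large $k$,
$$H_k(\zeta'*\vartheta')<(\alpha+\rho)k\quad\Longrightarrow\quad H_k(\vartheta')<\beta k .$$

Put $\varepsilon=\beta(1-\alpha)/5$. Fix $l$, independent of the piece, such that $H_{i,l}(\zeta')\ge(\alpha-\varepsilon)l$ for all $i$. Take $\delta$ from the inverse theorem, and let $\rho=\min(\varepsilon,\delta/2)$.

If the left side of the implication holds and $k$ is large, the inverse theorem applies. Let $k'$ be the number of indices $i\in\{1,\dots,k\}$ with $H_{i,l}(\zeta')\ge(1-\varepsilon)l$. By (7),
$$(\alpha-\varepsilon)k+(1-\alpha)k'\le H_k(\zeta')+O(l)\le(\alpha+\varepsilon)k+O(l).$$
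So $k'\le\frac25\beta k+O(l)$. Applying (7) to $\vartheta'$ now gives
$$H_k(\vartheta')\le k'+2\varepsilon k+O(l)\le\tfrac45\beta k+O(l)<\beta k.\qquad∎$$

Let $H(p)=-\sum p_i\log p_i$. By the subadditive ergodic theorem, $-\frac1n\log\lambda_{\omega|n}$ converges $\mu$-almost surely to a constant $\chi>0$.

**Proposition 9.** *We have $\alpha\ge\min(1,H(p)/\chi)$.*

*Proof.* Suppose not. Then $\alpha<1$, and there is $\chi'>\chi$ with $\alpha\chi'<H(p)$. Take $B>\chi'$ as in Proposition 3. Choose $\beta\in(0,1)$ with
$$H(p)-\alpha\chi'-\beta B>0,\tag{9}$$
and take $\rho$ from Lemma 8. Fix a large $k$, and let $n$ be large in terms of $k$. Put $n_0=\lceil\chi'n\rceil$ and $N=Bn$.

*Step 1: grouping the words.* Fix $x$. By (D2) and the Arzelà–Ascoli theorem, we can partition $\mathcal A^n$ into $O_k(n)$ classes such that any $w,w'$ in one class satisfy
$$|\tau_wx-\tau_{w'}x|\le2^{-k/\gamma},\qquad\sup_y\Big|\log\frac{\partial_yg_w(x,y)}{\partial_yg_{w'}(x,y)}\Big|\le2^{-k}.$$
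For any word $v$ and any $a\in\Sigma$,
$$y_{wva}(x)-g_{wv}(x,0)=\int_0^{y_a(\tau_{wv}x)}\partial_yg_w\big(x,g_v(\tau_wx,y)\big)\,\partial_yg_v(\tau_wx,y)\,dy .$$
Replace $w$ by a word $w'$ in the same class. By (D1) and (D2), the upper limit changes by $O(2^{-k})$ and the integrand changes by a factor $1+O(2^{-k})$. Hence
$$y_{wva}(x)=\big[g_{wv}(x,0)-g_{w'v}(x,0)\big]+y_{w'va}(x)+O(2^{-k}\lambda_{w'v}),\tag{10}$$
with a constant independent of $k$.

*Step 2: convolution structure.* Let $W$ have law $p^n$, let $\omega$ be independent of $W$ with law $\mu$, and let $\mathcal C$ be the class of $W$. Then $X=y_{W\omega}(x)$ has law $\hat\mu_x$.

Call a class *good* if it contains a word $w_*$ with $\lambda_{w_*}>2^{-n_0}$, and fix one such word in each good class. Since $\chi'>\chi$, the probability that $\mathcal C$ is good tends to 1 as $n\to\infty$, uniformly in $x$.

For a good class and $j\ge n_0$, write $\omega=va$, where $v$ is the prefix for which $w_*v$ has level $j$. Conditionally on $(\mathcal C,v)$, the variables $W$ and $a$ are independent, and $a$ has law $\mu$. By (10),
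$$X=A+Z+O(2^{-j-k}),\qquad A=g_{Wv}(x,0)-g_{w_*v}(x,0),\qquad Z=y_{w_*va}(x).$$
Here $A$ and $Z$ are conditionally independent, and the conditional law of $Z$ is a piece of level $j$. So Lemma 8 applies to $A+Z$.

If we also condition on $a$, then $Z$ becomes constant and the law of $A$ is unchanged. Thus $H_{j,k}$ of $X$ given $(\mathcal C,\omega)$ equals $H_{j,k}$ of $A$ given $(\mathcal C,v)$, up to $O(1)$.

Average these estimates and use concavity. For all $j\ge n_0$ we obtain
$$H_{j,k}(X)\ge\alpha k+\rho\big(H_{j,k}(X\mid\mathcal C,\omega)-\beta k\big)-\varepsilon_kk ,\tag{11}$$
where $\varepsilon_k\to0$ is independent of $x$, $j$ and $n$. The classes that are not good cost at most $2k$ times their total probability. This is absorbed in the error because $n$ is large in terms of $k$.

*Step 3: summing over scales.* We have
$$H_N(X\mid\mathcal C,\omega)\ge H_N(X\mid\omega)-O_k(\log n),\qquad H_{n_0}(X\mid\mathcal C,\omega)\le H_{n_0}(\hat\mu_x).$$
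Sum (11) over $n_0\le j<N$ and use (7):
$$H_N(\hat\mu_x)-H_{n_0}(\hat\mu_x)\ge\alpha(N-n_0)+\rho\big(H_N(X\mid\omega)-H_{n_0}(\hat\mu_x)-\beta N\big)-\varepsilon_kN-O_k(\log n).$$

By Proposition 3, outside a set of $(x,\omega)$ of measure $d^{-n}$, the $d^n$ points $y_{w\omega}(x)$ lie in distinct dyadic intervals of length $2^{-N}$. Therefore
$$\int H_N(X\mid\omega)\,dm(x)\ge(1-d^{-n})\,nH(p).$$
Integrate the summed inequality against $m$, divide by $n$, and let $n\to\infty$. Lemma 7 gives
$$0\ge\rho\big(H(p)-\alpha\chi'-\beta B\big)-\varepsilon_kB .$$
For large $k$ this contradicts (9). ∎

To reach Hausdorff dimension on every slice, we turn this into a moment bound that is uniform in $x$.

**Proposition 10.** *For every $0<\kappa<\min(1,H(p)/\chi)$ there are $q,C>0$ such that*
$$\int\hat\mu_x(B(y,\varrho))^q\,d\hat\mu_x(y)\le C\varrho^{q\kappa}\qquad\text{for all }x\in[0,1],\ \varrho>0 .$$

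*Proof.* Let $X_j=\lfloor2^jg_{w_j(\omega)}(x,0)\rfloor$. This is a function of $w_j(\omega)$, and $|X_j-2^jy_\omega(x)|\le2$.

Conditionally on $w_j(\omega)$, the variable $X_{j+k}$ takes at most $2^k+5$ values. By (8), its conditional law $(\pi_i)$ has entropy at least $\alpha_k-O(1)$. By Proposition 9 we can fix $k$ so that this entropy is always at least $\kappa k+4$.

On probability vectors of bounded length, $-q^{-1}\log\sum_i\pi_i^{1+q}$ converges uniformly to the Shannon entropy as $q\downarrow0$. So we can fix $q>0$ such that all these conditional laws satisfy
$$\sum_i\pi_i^{1+q}\le2^{-q(\kappa k+3)} .$$
By convexity, the same bound holds for the law of $X_{j+k}$ conditioned on $X_j$.

Put $U_j=\sum_i\mu(X_j=i)^{1+q}$. Each value of $X_{j+k}$ is compatible with at most 7 values of $X_j$. Hence
$$U_{j+k}\le7^q\sum_{i,i'}\mu(X_j=i,\ X_{j+k}=i')^{1+q}\le2^{-q\kappa k}U_j .$$
So $U_j\le2^{-q\kappa j}$ whenever $k$ divides $j$.

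Finally, $|y_\omega(x)-y_{\omega'}(x)|\le2^{-j}$ implies $|X_j(\omega)-X_j(\omega')|\le5$. The integral at $\varrho=2^{-j}$ is therefore at most $11^{1+q}U_j$. Monotonicity in $\varrho$ finishes the proof. ∎

## 5. Proofs of the theorems

In both theorems it suffices to prove two statements about the slices: the lower bound for Hausdorff dimension, and upper bounds for covering numbers that are uniform in $x$.

Indeed, if all slices have Hausdorff dimension at least $t$, then the attractor has Hausdorff dimension at least $1+t$ [Ma, Theorem 7.7]. If all slices are covered by $C\varrho^{-t}$ balls of radius $\varrho$, then the attractor is covered by $C'\varrho^{-1-t}$ such balls, because its leaves are uniformly Lipschitz.

### Proof of Theorem B

By (D2), $t_0$ is the zero of the decreasing function $t\mapsto\lim_n\frac1n\log\sum_{|w|=n}\lambda_w^t$.

*Upper bound.* For $t>t_0$, the sum of $\lambda_w^t$ over all words is finite. So there are $O_t(2^{jt})$ words of level $j$, and they give a cover of each slice by intervals of length $2^{-j}$. The upper bound 1 is trivial.

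*Lower bound.* Assume $\hat\Lambda$ is not a graph. By Proposition 10, Markov's inequality and the Borel–Cantelli lemma, each $\hat\mu_x$ has lower local dimension at least $\min(1,H(p)/\chi)$ almost everywhere. By the mass distribution principle, this number is a lower bound for $\dim_H\hat\Lambda_x$.

Let $0<t<\min(1,t_0)$. Apply this bound to $T^N$, with alphabet $\mathcal A^N$ and weights $p_w=\lambda_w^t/Z_N$, where $Z_N=\sum_{|w|=N}\lambda_w^t\to\infty$. By (D2), the corresponding exponent satisfies $\chi\le-\sum p_w\log\lambda_w+C$, with $C$ independent of $N$. Hence
$$H(p)\ge\log Z_N+t\chi-tC\ge t\chi$$
for large $N$. So $\dim_H\hat\Lambda_x\ge t$ for every $x$. ∎

### Proof of Theorem A

Define $F_w$ by $f^{|w|}(\tau_wx,\mathbf v)=(x,F_w(x,\mathbf v))$ for $\mathbf v\in D$. The derivative of $F_w(x,\cdot)$ has the form
$$\begin{pmatrix}a&0\\ b&e\end{pmatrix}.$$
Let $\nu_w=\sup|e|$, so that $\nu_w\le\lambda_w$. Each application of $f$ replaces $b/a$ by
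$$\frac{\partial_yh}{\partial_yg}+\frac{\partial_zh}{\partial_yg}\cdot\frac ba .$$
Since $\sup|\partial_zh/\partial_yg|<1$, the ratio $b/a$ stays bounded. The fibres therefore contract exponentially, and the arguments for (D1) and (D2) apply to $F_w$. We obtain
$$|a|\asymp\lambda_w,\qquad|e|\asymp\nu_w,\qquad|b|\le C\lambda_w,\qquad\nu_{wv}\asymp\nu_w\nu_v.\tag{12}$$

The leaves $\phi_\omega(x)=(y_\omega(x),z_\omega(x))=\lim_nF_{\omega|n}(x,0)$ are uniformly Lipschitz in $x$ and continuous in $\omega$. They satisfy $\phi_\omega(1)=\phi_{S\omega}(0)$. The number $s$ is the zero of $t\mapsto\lim_n\frac1n\log\sum_{|w|=n}\varphi^t(w)$, where
$$\varphi^t(w)=\lambda_w^{\min(t,1)}\,\nu_w^{\max(t-1,0)} .$$

*Upper bound.* If $s<1$, use the words of level $j$ as above, noting that $\operatorname{diam}F_w(x,D)\le C\lambda_w$.

If $s\ge1$, fix $t>s$ and stop each sequence at its first prefix $w$ with $\nu_w\le\varrho$. The set $F_w(x,D)$ lies within distance $\nu_w$ of the curve $F_w(x,[-1,1]\times\{0\})$, whose length is at most $C\lambda_w$. Since $\nu_w\asymp\varrho$, the number of $\varrho$-balls needed to cover $\Lambda_x$ is at most
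$$C\sum_{w\text{ stopped}}\frac{\lambda_w}{\nu_w}\le C_t\,\varrho^{-t}\sum_{\text{all }w}\varphi^t(w)=O_t(\varrho^{-t}).$$

*The planar attractor is not a graph.* If $\omega\ne\omega'$, then $\phi_\omega(x)\ne\phi_{\omega'}(x)$ for every $x$, since these points are images under an injective $f^n$ of points in different fibres. If all the $y_\omega$ coincided, the $z_\omega$ would have pairwise disjoint graphs, contradicting Lemma 1. So Proposition 10 applies.

*Separation of cylinders.* By compactness, $|\phi_\omega(x)-\phi_{\omega'}(x)|$ has a positive lower bound when $\omega_1\ne\omega_1'$.

The entries $a$ and $e$ have constant sign. So the average of the derivative of $F_w(x,\cdot)$ along any segment in $D$ also satisfies the first three bounds in (12). Its inverse thus has norm at most $C/\nu_w$. Applying this to the longest common prefix of two sequences, we find $c>0$ such that
$$|\phi_\omega(x)-\phi_{\omega'}(x)|>c\,\nu_{\omega|n}\qquad\text{whenever }\omega'|n\ne\omega|n.\tag{13}$$

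*Lower bound.* Fix $x$, a positive probability vector $p$, and $0<\kappa<\min(1,H(p)/\chi)$. Let $\mu_x$ be the law of $\phi_\omega(x)$. Let $\chi_2\ge\chi$ be the almost sure limit of $-\frac1n\log\nu_{\omega|n}$.

Write $\omega=w\tilde\omega$ with $|w|=n$, and put $\xi=\tau_wx$. By (13), (1) and (D2),
$$\mu_x\big(B(\phi_\omega(x),c\nu_w)\big)\le\mu([w])\cdot\hat\mu_\xi\big(B(y_{\tilde\omega}(\xi),C\nu_w/\lambda_w)\big).$$
Conditionally on $w$, the point $y_{\tilde\omega}(\xi)$ has law $\hat\mu_\xi$. By Proposition 10 and Markov's inequality, the last factor exceeds $n^{2/q}(\nu_w/\lambda_w)^\kappa$ with probability $O(n^{-2})$. Almost surely, this happens for only finitely many $n$.

Also $-\frac1n\log\mu([\omega|n])\to H(p)$ almost surely, and consecutive radii $c\nu_{\omega|n}$ are comparable. This bounds the lower local dimension of $\mu_x$ almost everywhere. Letting $\kappa$ increase to $\min(1,H(p)/\chi)$, we get
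$$\dim_H\Lambda_x\ge\frac{H(p)+\min(1,H(p)/\chi)\,(\chi_2-\chi)}{\chi_2}.\tag{14}$$

Now let $0<t<s$. Apply (14) to $f^N$ with weights $p_w=\varphi^t(w)/Z_N$, where $Z_N=\sum_{|w|=N}\varphi^t(w)\to\infty$. As in the proof of Theorem B, (12) gives
$$H(p)\ge\min(t,1)\,\chi+\max(t-1,0)\,\chi_2$$
for large $N$. In particular $\min(1,H(p)/\chi)\ge\min(t,1)$. The right side of (14) is then at least $\min(t,1)+\max(t-1,0)=t$. So $\dim_H\Lambda_x\ge s$ for every $x$. ∎

## 6. Remarks

**Finite smoothness.** The proof of case (a) uses only that $\eta$ and $g$ are $C^{r+1}$, where $\theta^{r-1}\le\Theta^{-5}$.

**Domination.** Theorem B does not use the inequality $|\partial_zh|<|\partial_yg|$. So the lower bound $\min(1,t_0)$ also holds if this inequality is assumed only on average, as in the definition of thinness in [MPR].

The upper bound $t_0$ does need more than the averaged inequality. Consider
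$$f(x,y,z)=\big(2x,\ \lambda y+\tfrac12\cos2\pi x,\ \lambda e^{\cos2\pi x-\varepsilon}z+\tfrac12\sin2\pi x\big).$$
For small $\lambda$ and $\varepsilon>0$, this map is injective, thin and transversal, and it satisfies the averaged inequality. At $\varepsilon=0$ we have $P(t_0\log|\partial_zh|)>0$, because $\cos2\pi x$ has mean zero and is not cohomologous to a constant. This persists for small $\varepsilon$. Theorem B applied to the $(x,z)$ factor then gives $\dim_H\Lambda_x>t_0$.

**What is not covered.** We do not treat $C^{1+\gamma}$ maps satisfying none of (a)–(c), or solenoids without a triangular form. We also do not study Hausdorff and packing measures in the critical dimension.
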